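\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Universality of covariance matrices under a finite energy condition}
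\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove bulk universality for covariance matrices $X^TX$ without assuming that any part of the $M\times N$ data matrix $X$ is independent of any other. The entries have bounded range and may be discrete, and $M\asymp N$. The only assumption on their dependence is finite energy: changing one entry changes the probability of the matrix by at most a constant factor. We show that the empirical distribution of the ratios of consecutive eigenvalue gaps converges to that of the Gaussian orthogonal ensemble. No decay of correlations, stationarity, concentration or smoothness is needed, and the spectral density need not have a limit. The theorem covers Ising, Potts and random cluster configurations at every temperature, including the critical one, and bipartite exponential random graphs in every phase. The proof shows that a failure of universality would shift the mean of a certain Gaussian variable when one entry is resampled, which finite energy forbids.
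\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the bulk eigenvalue gaps of a covariance matrix are universal as soon as no entry of the data can be predicted too well from the others. Let $X=(x_e)$ be a real $M\times N$ random matrix, with entries indexed by $e=(a,b)$. Fix $\theta>0$ and assume that
\[
\theta\le d:=N/M\le 1 .
\]
The upper bound can always be arranged by transposition. We suppose that $X$ has a density $p$ with respect to a product $\bigotimes_e\mu_e$ of probability measures on $\R$, with means $m_e$, such that
\begin{equation}\label{ass1}
\operatorname{diam}\operatorname{supp}\mu_e\le\theta^{-1},\qquad \Var\mu_e\ge\theta,\qquad \sum_e m_e^2\le\theta^{-1}MN .
\end{equation}
The dependence between the entries is restricted only by the \emph{finite energy condition}
\begin{equation}\label{ass2}
p(X)\le\theta^{-1}p(X')\quad\text{whenever $X$ and $X'$ differ in one entry.}
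\end{equation}
Thus $\log p$ is an arbitrary function with bounded differences. Both $p$ and the $\mu_e$ may depend on $N$ in any way.

Condition \eqref{ass2} comes from percolation theory \cite{NS,BK}. It allows phase transitions, long-range order and hard-to-detect global structure. In particular it does not imply the Marchenko--Pastur law, or even that the spectral distribution is close to a deterministic one. The universality conjecture predicts that local statistics should be insensitive to all such features. We confirm this prediction in the bulk.

\subsection{Review of previous work}
For independent entries, bulk universality of covariance matrices was proved under regularity or moment matching conditions in \cite{ESYY,TV}. Pillai and Yin \cite{PY} removed these conditions and also proved edge universality. They aimed beyond independent entries: their local law needs only independent columns with concentrated linear and quadratic forms. This line has been developed by Bao and Xu \cite{BX}, Fan, Ma, Paquette and Wang \cite{FMPW}, Ma and Misiakiewicz \cite{MM}, and Chen and Lyu \cite{CL}. These papers prove local laws or the Tracy--Widom law, and all keep the columns independent.

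For symmetric matrices with dependence in both directions, bulk universality is known when correlations decay sufficiently fast; see Ajanki, Erd\H os and Kr\"uger \cite{AEK}, Che \cite{Che}, and Erd\H os, Kr\"uger and Schr\"oder \cite{EKS}. A comparison of spectra for nonlinear fields with exponentially decaying dependence is given in \cite{BDM}. For Curie--Weiss entries, the global law and the largest eigenvalue are studied in \cite{FH}. Bourgade and Huang \cite{BH} recently characterized the sine process by its loop equations, which they verify in applications by means of local laws.

These proofs of bulk universality start from a local law around a deterministic density. Under \eqref{ass2} there is no such density.

\subsection{Key results}
Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $X^TX$. Since there is no density with which to rescale the gaps, we use their ratios, as is customary in physics \cite{ABGR}. Fix $n\ge1$ and a bounded Lipschitz function $F:\R^n\to\R$. For an increasing sequence $x$ put
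\[
F_i(x)=F\Bigl(\log\frac{x_{i+2}-x_{i+1}}{x_{i+1}-x_i},\dots,\log\frac{x_{i+n+1}-x_{i+n}}{x_{i+1}-x_i}\Bigr),
\]
and $F_i(x)=0$ if this is undefined. Let $\la F\ra$ be the limit of $\E N^{-1}\sum_iF_i$ for the eigenvalues of the $N\times N$ Gaussian orthogonal ensemble (GOE).

\begin{theorem}[Universality of eigenvalue gaps]\label{main}
Assume \eqref{ass1} and \eqref{ass2}. Then for every $n$ and $F$,
\[
\lim_{N\to\infty}\E\,\Bigl|\frac1N\sum_{i}F_i(\lambda)-\la F\ra\Bigr|=0 .
\]
\end{theorem}

The sequence of laws is arbitrary, so the convergence is uniform for fixed $\theta$. It therefore extends to mixtures of such laws.

\begin{corollary}\label{cor}
Let $S\subset\R$ be a fixed finite set with at least two elements, and let $\theta_0>0$. Suppose that $X$ has entries in $S$ and
\[
\PP\bigl(x_e=s\mid x_{e'},\ e'\ne e\bigr)\ge\theta_0\qquad\text{for all $e$ and all $s\in S$}.
\]
Then the conclusion of Theorem \ref{main} holds.
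\end{corollary}

This is the case where $\mu_e$ is uniform on $S$.

\begin{remark}
The hypothesis of Corollary \ref{cor} is immediate in the following examples.
\begin{enumerate}
\item[(i)] Spin systems with uniformly summable interactions, at any positive temperature and with any boundary condition. The critical Ising model on an $M\times N$ grid is one of them.
\item[(ii)] Random cluster measures with fixed nondegenerate parameters, the edges being arranged in a matrix in any order.
\item[(iii)] Bipartite exponential random graphs, where $\log p$ is $MN$ times a fixed combination of subgraph densities.
\item[(iv)] $p\propto e^{-\beta\operatorname{dist}(X,\mathcal S)}$, where $\beta$ is fixed, $\operatorname{dist}$ is the Hamming distance and $\mathcal S$ is any nonempty set of matrices. One may even choose $\mathcal S$ to consist of matrices with non-universal gaps.
\end{enumerate}
\end{remark}

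\subsection{Main ideas}
Fix a rule for moving a few consecutive singular values, depending on the nearby gaps, and apply it throughout the spectrum. This defines a direction $g=(g_e)$ in the space of matrices. Changing the entry $e$ by $t$ changes $g_e$ by about $tq_e$. The average of $q_e$ is exactly the defect in the equilibrium equation of the log-gas.

We show that, for a uniformly chosen entry, $g_e$ is a centered Gaussian variable conditionally on $q_e$ and on a variance parameter. By \eqref{ass2}, resampling the entry changes the law of these variables by a bounded factor. But a shifted Gaussian has unbounded density with respect to the centered one. Hence $q_e=0$.

The main difficulty is to find a Gaussian variable in a model with no independence. We use Stein's method \cite{Stein}. We integrate by parts along the rotation of two singular vectors whose indices differ by $m$, and sum over $m\le K$ with weight $1/m$. The terms of Stein's identity gain a factor $\log K$. The unknown law contributes only $O(\sqrt{\log K})$, by the Cauchy--Schwarz inequality. The same rotations generate the eigenvector flow of Bourgade and Yau \cite{BY}, but no Gaussian component is added here.

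The equilibrium equation says that a block of singular values, given the others, is a log-gas. Conditioning in this way goes back to Bourgade, Erd\H os and Yau \cite{BEY}. Related characterizations of the sine process appear in \cite{DHLM,EHL,As,ChL,BH}. Since we have no rigidity estimates, we include a version that needs none. It uses convexity in the spirit of \cite{EHL} and screening in the spirit of \cite{LS}.

\subsection{Comments on the scope}
Theorem \ref{main} averages over the index and gives no rate. We treat only real entries of bounded range. Tracy--Widom universality cannot hold in this generality, because \eqref{ass1} and \eqref{ass2} allow outliers. Some bound in \eqref{ass2} is needed: if $\theta^{-1}$ is replaced there by $N^3$, a sign matrix can equal the all-ones matrix with probability tending to one.

\subsection{Organization of the paper}
Section \ref{s2} fixes notation. Section \ref{s3} states the a priori bounds and the result on log-gases. Section \ref{s4} deduces Theorem \ref{main} from these and from a Stein identity, which is proved in Sections \ref{s5} and \ref{s6}. Sections \ref{s7} and \ref{s8} prove the statements of Section \ref{s3} and do not use Sections \ref{s4}--\ref{s6}.

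\section{Preliminaries}\label{s2}

We call the $M+N$ rows and columns of $X$ \emph{sites}. Inside an expectation, $i$ is a uniform index in $\{1,\dots,N\}$, $c,c'$ are uniform sites, and $e=(a,b)$, $e_0$, $e_1$ are uniform entries. They are independent of each other and of $X$. We write $\E_e$, $\E_c$ for partial averages. The constants in $\lesssim$ and $O(\cdot)$ may depend on $\theta$ and on fixed objects such as test functions.

A sequence $Z\ge0$ is uniformly integrable (UI) if $\lim_{\Lambda\to\infty}\limsup_N\E Z\1(Z>\Lambda)=0$. We use two facts, both proved by truncation.
\begin{enumerate}
\item[(U1)] Suppose $Z_1,Z_2$ are UI and conditionally independent, and the conditional mean of $Z_2$ is bounded. Then $Z_1Z_2$ is UI.
\item[(U2)] If $Z_i$ is UI, then $\E\max_jZ_j=o(N)$.
\end{enumerate}

Define
\[
H=\sqrt N\begin{pmatrix}0&X\\X^T&0\end{pmatrix},\qquad G(z)=(H-z)^{-1},\qquad \cG=NG,\qquad s_j=\sqrt{N\lambda_j}.
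\]
In these units the gaps will be of order one. Choose singular vectors $(u_j,v_j)$ measurably, and multiply each pair by an independent random sign. Then $\psi_{\pm j}=(u_j,\pm v_j)/\sqrt2$ are eigenvectors of $H$ with eigenvalues $s_{\pm j}=\pm s_j$. Complete them to an orthonormal basis by $M-N$ null vectors of the form $(u,0)$. The letter $\alpha$ runs over the whole basis.

By the spectral theorem, if $|z-z'|\lesssim1$ and $\im z\asymp\im z'\asymp1$, then
\begin{equation}\label{harnack}
\im G_{cc}(z)\asymp\im G_{cc}(z'),\qquad |G_{cc'}(z)-G_{cc'}(z')|\lesssim|z-z'|(\im G_{cc}\im G_{c'c'})^{1/2}.
\end{equation}

For $j\ge1$ put
\[
w_{\alpha j}(e)=N\bigl(\psi_\alpha(a)\psi_j(b)+\psi_j(a)\psi_\alpha(b)\bigr).
\]
As functions of $e$ these are mutually orthogonal, apart from the identities $w_{kj}=w_{jk}$ and $w_{-k,j}=-w_{-j,k}$. Moreover
\begin{equation}\label{orth}
\E_ew_{jj}^2=d,\qquad w_{-j,j}=0,\qquad \E_ew_{\alpha j}^2=d/2\quad(\alpha\ne\pm j).
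\end{equation}
A dot denotes $\sqrt N\,\partial/\partial x_e$. For a simple eigenvalue,
\begin{equation}\label{dots}
\dot s_j=w_{jj}(e),\qquad \dot\psi_j=\sum_{\alpha\ne j}\frac{w_{\alpha j}(e)}{s_j-s_\alpha}\psi_\alpha .
\end{equation}
To an $M\times N$ matrix $B$ we associate the symmetric matrix $\cB$ with off-diagonal blocks $B/\sqrt N$ and $B^T/\sqrt N$. Then
\begin{equation}\label{Bjk}
\cB_{jk}:=\la\psi_j,\cB\psi_k\ra=d^{-1}\sqrt N\,\E_eB_ew_{jk}(e),\qquad \|\cB\|_F^2=2M\,\E_eB_e^2 .
\end{equation}

Let $X'$ be obtained from $X$ by replacing $x_e$ with an independent sample $y$ of $\mu_e$. From now on $\E_e$ also averages over $y$. Choose the signs for $X'$ so that $\la\psi_j,\psi_j'\ra\ge0$, breaking ties at random. Write
\[
Z'=Z(X'),\qquad\Delta Z=Z'-Z,\qquad t=y-x_e,\qquad \bar y=(y-m_e)/\Var\mu_e .
\]
Then $t$ and $\bar y$ are bounded, and $\E[\bar yt\mid X,e]=1$.

\begin{lemma}[Resampling]\label{resample}
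\textup{(i)} Exchanging $X$ and $X'$ multiplies the law of $(X,X',e)$, signs included, by a factor between $\theta$ and $\theta^{-1}$.

\textup{(ii)} There is a matrix $Y(X)$ with bounded entries such that, for every fixed $e$ and bounded $\phi$,
\[
\E[Y_e\phi(X)]=\E[\bar y\,\phi(X')]=\E[\bar y\,\Delta\phi].
\]
\end{lemma}

\begin{proof}
Part (i) is \eqref{ass2}. For (ii), the conditional density $p_e$ of $x_e$ given the other entries lies in $[\theta,\theta^{-1}]$. Take $Y_e=(x_e-m_e)/(p_e\Var\mu_e)$.
\end{proof}

We refer to (i) as \emph{exchange}. The matrix $\mathcal Y$ associated with $Y$ satisfies $\|\mathcal Y\|_F^2\lesssim N$. Note also that \eqref{ass2} passes to marginal and conditional laws of subsets of the entries.

\section{A priori bounds and log-gases}\label{s3}

\begin{theorem}[Delocalization and size of the gaps]\label{deloc}
The variable $N\psi_i(c)^2$ is UI, and $\log(s_{i+1}-s_i)$ is tight. Moreover
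\[
\lim_{\Lambda\to\infty}\sup_m\limsup_N\PP(s_{i+m}-s_i>\Lambda m)=0 .
\]
\end{theorem}

\begin{definition}
Fix an integer $R\ge R_0(\theta)$ and $\eps>0$. An index $i\in(R,N-R]$ is \emph{regular} if the $2R$ gaps between $s_{i-R},\dots,s_{i+R}$ lie in $[\eps,\eps^{-1}]$. Put
\[
z_i=s_i+\sqrt{-1},\qquad A_i=\sum_c|G_{cc}(z_i)| .
\]
Given a large parameter $A$, we call $i$ \emph{active} if it is regular and $A_i\le4A$. The indicator of this event is $\1_i$.
\end{definition}

When the argument of $G$ is omitted, it is $z_i$. \emph{We always let $N\to\infty$ first and $A\to\infty$ afterwards.} The terms $o(1)$, $O(1)$, UI and convergence in probability refer to this iterated limit, and constants do not depend on $A$. In particular, anything that vanishes as $N\to\infty$ for each fixed $A$ is $o(1)$.

\begin{theorem}[Green function bounds]\label{green}
\textup{(i)} $\E\1_i\im\Tr G\lesssim1$. If $\sum^{(L)}$ denotes the sum over all $\alpha$ except the positive indices within distance $L$ of $i$, then
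\[
\lim_{L\to\infty}\sup_A\limsup_N\E\1_i\sum\nolimits^{(L)}|s_\alpha-z_i|^{-2}=0 .
\]
\textup{(ii)} The variables $\1_i|\cG_{cc}|$ and $\1_i|\cG_{cc'}|^2$ are UI.

\noindent\textup{(iii)} The variable $A_i$ is tight.
\end{theorem}

The last input does not involve matrices. Let $U$ be a convex $C^1$ function on an open interval, tending to $+\infty$ at both ends. A \emph{convex log-gas} is a probability measure on a slice $\{x_1<\dots<x_K,\ \sum x_l=\mathrm{const}\}$ with density proportional to $e^{-\cH}$, where
\begin{equation}\label{energy}
\cH(x)=\sum_lU(x_l)-\sum_{l<j}\log(x_j-x_l).
\end{equation}

\begin{theorem}[Convex log-gases]\label{loggas}
As $K\to\infty$, we have $\E|K^{-1}\sum_lF_l(x)-\la F\ra|\to0$, uniformly over all convex log-gases with $K$ particles.
\end{theorem}

\section{Universality of eigenvalues in the bulk}\label{s4}

Let $\chi_i=\min\{1,(2-A_i/A)_+\}$. By Theorem \ref{green}(iii), $\chi_i=1$ with probability $1-o(1)$.

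\begin{definition}
A \emph{coefficient} is a family $k_i=\chi_i\kappa_i$, where $\kappa_i$ is a fixed function $\kappa\in C_c^\infty((0,\infty)^{2R})$ of the gaps between $s_{i-R},\dots,s_{i+R}$. We set $k_i=0$ for $i\notin(R,N-R]$. We choose $\eps$ so that $\kappa$ is supported in $[2\eps,(2\eps)^{-1}]^{2R}$. We define
\[
\dot k_i=\chi_i\sum_j\frac{\partial\kappa_i}{\partial s_j}w_{jj}(e),
\]
so that $\chi_i$ is never differentiated.
\end{definition}

Fix $L<R$ and coefficients $k^l=\chi\kappa^l$, $1\le l\le L$, with $\sum_l\kappa^l=0$. Put $f_j=\sum_lk^l_{j-l}$. Then $f$ and its partial sums are bounded. Define
\begin{equation}\label{gq}
g_e=N^{-1/2}\sum_jf_jw_{jj}(e),\qquad q_e=N^{-1/2}\dot g_e=\frac1N\sum_j\bigl(\dot f_jw_{jj}(e)+f_j\dot w_{jj}(e)\bigr).
\end{equation}
By \eqref{dots}, $\dot w_{jj}(e)=2\sum_{\alpha\ne j}w_{\alpha j}(e)^2/(s_j-s_\alpha)$. Hence \eqref{orth} gives
\begin{equation}\label{meanq}
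\E_eq_e=\frac dN\sum_i\chi_i\sum_{l=1}^L\Bigl(\frac{\partial\kappa^l_i}{\partial s_{i+l}}+\sum_{\alpha\ne\pm(i+l)}\frac{\kappa_i^l}{s_{i+l}-s_\alpha}\Bigr).
\end{equation}

\begin{theorem}[Stein identity]\label{stein}
\textup{(i)} $|q_e|$ is UI. Both $\Delta g_e-tq_e$ and $\Delta q_e$ tend to zero in probability.

\textup{(ii)} There is a constant $C$ with the following property. For every $\delta>0$ there are functions $\sigma_e(X)\ge0$ such that $\E\sigma_e^2\le C$, $\Delta\sigma_e\to0$ in probability, and
\[
\bigl|\E\,(g\Psi-\sigma^2\partial_g\Psi)(g_e,t,\sigma_e,q_e)\bigr|\le\delta\|\Psi\|_\infty+o(1)
\]
for every $\Psi(g,t,\sigma,q)$ in $C_c^\infty(\R^4)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: $q_e\to0$ in probability.} Suppose not. Since $\E g_e^2\lesssim1$, we can choose sequences $\delta\to0$, $A\to\infty$ and $N\to\infty$ along which $(g_e,t,\sigma_e,q_e)$ converges in law to a vector $(g,t,\sigma,q)$ with $\PP(q\ne0)>0$. We can also arrange that the errors in Theorem \ref{stein} vanish along these sequences, for a countable dense set of $\Psi$.

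In the limit, $\E[g\Psi]=\E[\sigma^2\partial_g\Psi]$ for all $\Psi$. So, given $(t,\sigma,q)$, the variable $g$ has law $\mathcal N(0,\sigma^2)$. By exchange and Theorem \ref{stein}, the law of
\[
(g+tq,\,-t,\,\sigma,\,q)
\]
is at most $\theta^{-1}$ times the law of $(g,t,\sigma,q)$. Condition on the last three coordinates. It follows that almost surely $\mathcal N(tq,\sigma^2)$ has a bounded density with respect to $\mathcal N(0,\sigma^2)$. This forces $tq=0$, whether or not $\sigma$ vanishes. By \eqref{ass1} there is $c_0>0$ with $\PP(|t|\ge c_0\mid X,e)\ge c_0$. Hence $q=0$ almost surely, a contradiction.

\emph{Step 2: the equilibrium equation.} By Step 1 and uniform integrability, $\E q_e=o(1)$. By Theorem \ref{deloc}, we may pass to a subsequence along which $(s_{i+l}-s_i)_{l\in\mathbb Z}$ converges in law to a strictly increasing sequence $(x_l)$ with $x_0=0$. The same theorem shows that $s_i\to\infty$ in probability. We may therefore add the term $\alpha=-(i+l)$ to \eqref{meanq}.

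Because $\sum_l\kappa^l=0$, an index $\alpha$ outside the window contributes $O(\1_i|s_\alpha-z_i|^{-2})$ to the sum over $l$. By Theorem \ref{green}(i) and Fatou's lemma, $\sum_{j\ne0}x_j^{-2}<\infty$ almost surely, and we can pass to the limit:
\begin{equation}\label{kms}
\E\sum_{l=1}^L\Bigl(\frac{\partial\kappa^l}{\partial x_l}-\kappa^l\frac{\partial\cH}{\partial x_l}\Bigr)=0 .
\end{equation}
Here the integrand is integrable, and $\cH$ is the energy \eqref{energy} of $x_1,\dots,x_L$ in the convex potential
\[
U(x)=-\log x-\sum_{j\notin[0,L]}\Bigl(\log\Bigl|1-\frac x{x_j}\Bigr|+\frac x{x_j}\Bigr),\qquad 0<x<x_{L+1}.
\]

Let $\mathcal F$ be generated by $x_1+\dots+x_L$ and the $x_j$ with $j\notin[1,L]$. Multiplying all $\kappa^l$ by a smooth function of finitely many of these variables creates no new term in \eqref{kms}. Since $R$ is arbitrary, a monotone class argument shows that \eqref{kms} holds conditionally on $\mathcal F$. Thus $e^{\cH}$ times the conditional law of $(x_1,\dots,x_L)$ has zero distributional gradient along the slice. This conditional law is therefore a convex log-gas.

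\emph{Step 3.} Let $L'=L-n-1$. Then
\[
\limsup_N\E\Bigl|\frac1N\sum_jF_j(s)-\la F\ra\Bigr|\le\lim_N\E\Bigl|\frac1{L'}\sum_{l=1}^{L'}F_{i+l}(s)-\la F\ra\Bigr|=\E\Bigl|\frac1{L'}\sum_{l=1}^{L'}F_l(x)-\la F\ra\Bigr| .
\]
By Theorem \ref{loggas}, the right side tends to zero as $L\to\infty$. Finally, $N(\lambda_{j+1}-\lambda_j)=(s_{j+1}-s_j)(s_{j+1}+s_j)$ and $s_i\to\infty$, so $F_i(\lambda)-F_i(s)\to0$ in probability. Every subsequence has a further subsequence to which this argument applies, and the theorem follows.
\end{proof}

\section{Resampling one entry}\label{s5}

\subsection{Perturbation estimates}
The effect of the entry $e=(a,b)$ near $s_i$ is measured by
\[
\omega=\omega_i(e)=N\bigl(|G_{aa}||G_{bb}|+|G_{ab}|^2\bigr).
\]
Fix $A$. By Theorem \ref{green}(ii) and (U1), the variable $\1_iN\omega$ is UI as $N\to\infty$. Hence
\begin{equation}\label{omega}
\E_e\1_iN\omega\lesssim A^2,\qquad \E\,\1_iN\omega\min(1,\sqrt\omega)\to0,\qquad \E\max_j\1_j\omega_j\to0 .
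\end{equation}
We call a variable $Z$ \emph{negligible} if $N\E|Z|^2=o(1)$. Let $\cA$ be the event that $i$ is active and $\omega\le\omega_0$, where $\omega_0$ is a small constant.

\begin{lemma}\label{pert}
Let $k$ be a coefficient, and let $j,j'$ be at distance less than $R$ from $i$.

\textup{(i)} If $i$ is active, then
\[
|w_{jj'}(e)|+|\dot\psi_j|+|\dot k_i|\lesssim\sqrt{N\omega},\qquad |\dot w_{jj'}(e)|\lesssim N\omega,\qquad \E_e|\dot\psi_j|^2\lesssim\im\Tr G .
\]

\textup{(ii)} On $\cA$ we have $|\Delta G_{aa}|\lesssim\sqrt\omega|G_{aa}|$ and $|\Delta\psi_j(a)|\lesssim\sqrt{\omega|G_{aa}|}$, and likewise for $b$. Moreover
\[
\Bigl|\Delta s_j-\frac{t\dot s_j}{\sqrt N}\Bigr|+\Bigl|\Delta\psi_j-\frac{t\dot\psi_j}{\sqrt N}\Bigr|\lesssim\omega,\qquad
\Bigl|\Delta w_{jj'}(e)-\frac{t\dot w_{jj'}(e)}{\sqrt N}\Bigr|\lesssim\omega\sqrt{N\omega}.
\]

\textup{(iii)} For any matrix $\cB$ not depending on $(e,y)$, we have $N\E_e\1_\cA|\cB\Delta\psi_j|^2\lesssim A^2\|\cB G\|_F^2$.

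\textup{(iv)} Outside $\cA$, if $k_i$ or $\dot k_i$ is nonzero then $\1_i\omega\gtrsim1$, and if $k_i'\ne0$ then $\1_i'\omega'\gtrsim1$.

\textup{(v)} On $\cA$ we have $|\Delta k_i|\lesssim\sqrt\omega$. The variable $\Delta k_i-t\dot k_i/\sqrt N$ is negligible.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the matrix with columns $\delta_a|G_{aa}|^{-1/2}$ and $\delta_b|G_{bb}|^{-1/2}$, where $\delta_c$ is a coordinate vector. Then
\[
\Delta H=\Gamma\Theta\Gamma^T,\qquad\Theta=\vartheta\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\vartheta=t\sqrt{N|G_{aa}||G_{bb}|}.
\]
For $|\lambda-s_j|\le\eps/2$ put $S_j(\lambda)=\sum_{\alpha\ne j}\psi_\alpha\psi_\alpha^T/(\lambda-s_\alpha)$. The spectral coefficients of $S_j+G$ and of $S_j^2=-\partial_\lambda S_j$ are $O(|s_\alpha-z_i|^{-2})$. Therefore
\begin{equation}\label{sizes}
\Gamma^T\psi_j,\ S_j\Gamma,\ G\Gamma=O(1),\qquad \vartheta,\ \vartheta\,\Gamma^TS_j\Gamma,\ \vartheta\,\Gamma^TG\Gamma=O(\sqrt\omega).
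\end{equation}
Together with \eqref{orth} and \eqref{dots}, these bounds give (i).

Now work on $\cA$, with $t\ne0$. At the fixed point $z_i$,
\begin{equation}\label{Tmat}
G'=G-G\Gamma T\Gamma^TG,\qquad T=(\Theta^{-1}+\Gamma^TG\Gamma)^{-1}.
\end{equation}
Inverting the $2\times2$ matrix gives $T_{12}=\vartheta(1+O(\sqrt\omega))$ and $T_{11},T_{22}=O(\vartheta^2)$. So $G_{aa}$ and $G_{bb}$ change by factors $1+O(\sqrt\omega)$, the quantity $\omega$ grows by at most a bounded factor, and $G'-G$ has trace norm $O(\sqrt\omega)$. The same is true along the segment from $H$ to $H'$.

Along this segment, an eigenvalue at bounded distance from $s_i$ moves at speed $\la\psi,\Delta H\psi\ra=O(\sqrt\omega)$, where $\psi$ is a corresponding unit eigenvector. Hence $|\Delta s_m|\lesssim\sqrt\omega$ for $|m-i|\le R$. By \eqref{harnack}, the bounds on $G_{aa}$, $G_{bb}$ and $\omega$ survive the move from $z_i$ to $z_i'$, and
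\begin{equation}\label{dA}
|\Delta A_i|\lesssim\sqrt\omega+A_i|\Delta s_i| .
\end{equation}

Project the eigenvalue equation for $H'$ onto $\psi_j$ and onto its orthogonal complement. With $S_j=S_j(s_j')$ and $\widetilde T=\Theta(1-\Gamma^TS_j\Gamma\Theta)^{-1}$, this gives
\[
\Delta s_j=\psi_j^T\Gamma\widetilde T\Gamma^T\psi_j,\qquad \psi_j'=(1+O(\omega))\bigl(\psi_j+S_j\Gamma\widetilde T\Gamma^T\psi_j\bigr).
\]
By \eqref{sizes}, replacing $\widetilde T$ by $\Theta$ and $s_j'$ by $s_j$ changes $\Delta s_j$, $\psi_j'$ and $\Gamma^T\psi_j'$ by $O(\omega)$. This proves (ii). The same formula gives
\[
|\cB\Delta\psi_j|^2\lesssim\omega^2|\cB\psi_j|^2+N|G_{bb}|\,|\cB S_j\delta_a|^2+N|G_{aa}|\,|\cB S_j\delta_b|^2 .
\]
Expanding $S_j(\lambda)$ in a geometric series around $s_j$ shows that $\E_e\sup_\lambda|\cB S_j(\lambda)\delta_a|^2\lesssim\|\cB G\|_F^2/N$, and likewise for $b$. This proves (iii).

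The first claim in (iv) is clear. If $k_i'\ne0$ and $\omega'$ is small, apply the preceding bounds with $X$ and $X'$ exchanged. The margins in the definition of a coefficient then show that $\cA$ holds. This proves the second claim.

For (v), the first bound follows from $|\Delta s_m|\lesssim\sqrt\omega$ and \eqref{dA}. The complement of $\cA$ gives a negligible contribution, by (iv), \eqref{omega} and exchange. By \eqref{dA} and (ii),
\[
N\E\1_\cA(\Delta\chi_i)^2\lesssim\E\1_i(A_i/A)^2+o(1)=o(1),
\]
since $A_i$ is tight. It remains to see that $\1_\cA(\Delta s_m-tw_{mm}/\sqrt N)$ is negligible for $|m-i|\le R$. For $|m-i|<R$ this follows from (ii). For $m=i\pm R$, the proof of (ii) applies when $s_m$ is at distance at least $\eps'$ from the rest of the spectrum, with constants depending on $\eps'$. The opposite event contributes $O(A^2)$ times its probability. By Theorem \ref{deloc}, this vanishes as $\eps'\to0$ for fixed $A$.
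\end{proof}

\begin{lemma}\label{gexp}
We have $\E\dot g_{e_0}^2\lesssim1$, and $\Delta g_{e_0}-t\dot g_{e_0}/\sqrt N$ is negligible.
\end{lemma}

\begin{proof}
The matrix $g$ is a finite sum of matrices $\sqrt N\sum_ik_iu_{i+l}v_{i+l}^T$. We drop $l$ from the notation. We must expand $\sum k_iu_iv_i^T$ with an error whose squared Frobenius norm has mean $o(1)$.

For any vectors $\zeta_i$ we have $\|\sum\zeta_iv_i^T\|_F^2=\sum|\zeta_i|^2$, and similarly for $v_i'$, $u_i$ and $u_i'$. With Lemma \ref{pert} and Theorem \ref{green}(i), this proves the first claim. It also controls every error term except $\sum k_i'\Delta u_i\Delta v_i^T$, where the sum is over the indices for which $\cA$ holds.

For these indices, orthonormality gives $\la\Delta u_i,\Delta u_j\ra=-\la u_i,\Delta u_j\ra-\la\Delta u_i,u_j\ra$. The first-order terms on the right cancel. So the Gram matrix of the $\Delta u_i$ has squared Frobenius norm $O(\sum\omega_i^2)$, and the same holds for the $\Delta v_i$. By the Cauchy--Schwarz inequality, the remaining term has squared norm $O(\sum\omega_i^2)$. Now use \eqref{omega}.
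\end{proof}

\subsection{Slow variables}
A \emph{basic array} is a vector $W(e_0)\in\R^N$ with coordinates
\[
W_i(e_0)=N^{-1/2}k_i\,P_i(c)\,\widetilde P_i(\tilde c),
\]
where $c,\tilde c$ are the two sites of $e_0$ in either order. Here $k$ is a coefficient, $\widetilde P_i=\sqrt N\psi_{i+\tilde l}$, and $P_i(c)$ is either $\sqrt N\psi_{i+l}(c)$ or $h(\cG_{cc}(z_i))$. We require $|l|,|\tilde l|<R$ and $h\in C_c^\infty(\mathbb C;\R)$. An \emph{array} is obtained from finitely many basic arrays by sums and concatenation. By (U1), $|W(e_0)|^2$ is UI.

\begin{lemma}\label{slow}
Let $W$ be an array.

\textup{(i)} $\E\sup_{|\gamma|\le1}N\E_e\la\gamma,\Delta W(e_0)\ra^2=o(1)$.

\textup{(ii)} $\Delta|W(e_0)|$ is negligible.

\textup{(iii)} At the resampled entry itself, $|\Delta W(e)|\to0$ in probability.
\end{lemma}

\begin{proof}
For (i) and (iii) we may take $W$ basic.

We first show that $\Delta(k_iP_i\widetilde P_i)$ agrees with its first-order term up to a negligible error. If $P$ is an eigenvector, this follows from Lemma \ref{pert}. Suppose that $P=h(\cG_{cc})$, with $h$ supported in the disc of radius $\Lambda-1$. Put
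\[
\Omega=N\omega+|\cG_{ca}\cG_{cb}|^2+|\cG_{bb}||\cG_{ca}|^2+|\cG_{aa}||\cG_{cb}|^2 .
\]
Since $\E_e|\cG_{ca}|^2\lesssim\im\cG_{cc}$, fact (U1) shows that $\1_i\1(|\cG_{cc}|\le\Lambda)\Omega$ is UI for fixed $A$. On $\cA\cap\{|\cG_{cc}|\le\Lambda\}$, formulas \eqref{Tmat} and \eqref{harnack} give
\[
\Delta\cG_{cc}=\frac{t\dot\cG_{cc}}{\sqrt N}+O\Bigl(\frac\Omega N\Bigr),\qquad \dot\cG_{cc}=-2\cG_{ca}\cG_{cb}+w_{ii}(e)\,\partial_z\cG_{cc}=O(\sqrt\Omega).
\]
The error in $\Delta P_i$ is thus $O(\min\{\Omega/N,\sqrt{\Omega/N}\})$, which is negligible. If instead $|\cG_{cc}|>\Lambda$ and $k_i'P_i'\ne0$, the same expansion started from $X'$ forces $\Omega'\gtrsim N$. By exchange this has probability $o(1/N)$. Finally, the cross term $\1_\cA\Delta(k_iP_i)\Delta\widetilde P_i$ is negligible. Indeed $\E_{\tilde c}(\Delta\widetilde P_i)^2\lesssim\omega$ on $\cA$, while $\E_c(\Delta(k_iP_i))^2$ is bounded and tends to zero in probability for fixed $A$.

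Next we bound the first-order term. For real $\gamma_i$ supported on active indices,
\[
\E_e\Bigl(\sum_i\gamma_i\dot k_i\Bigr)^2\lesssim\sum_i\gamma_i^2,\qquad \E_e\Bigl(\sum_i\gamma_i\dot P_i(c)\Bigr)^2\lesssim\sum_i\gamma_i^2\bigl(1+\im\cG_{cc}(z_i)\bigr).
\]
For $k$ and for eigenvectors, this follows from \eqref{dots} and the orthogonality of the $w_{\alpha j}$. For $P=h(\cG_{cc})$, only indices with $|\cG_{cc}(z_i)|\le\Lambda$ contribute. The Gram matrix of the functions $\cG_{ca}(z_i)\cG_{cb}(z_i)$, averaged over all pairs of sites $(a,b)$, then has entries
\[
O\bigl(N^2|(G(z_i)G(z_j)^*)_{cc}|^2\bigr)=O\bigl(|z_i-\bar z_j|^{-2}\bigr)
\]
by the resolvent identity. Its norm is bounded because the $s_i$ with $i$ regular are $\eps$-separated.

Consequently the first-order term contributes to (i) at most a constant times
\[
N^{-1}\E\max_i\1_i\Bigl(P_i^2\widetilde P_i^2+(1+\im\cG_{cc})\widetilde P_i^2+P_i^2(1+\im\cG_{\tilde c\tilde c})\Bigr).
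\]
This is $o(1)$ by (U1) and (U2), which proves (i).

By convexity, $\la W/|W|,\Delta W\ra\le\Delta|W|\le\la W'/|W'|,\Delta W\ra$, with $0/0=0$. So (ii) follows from (i) and exchange.

For (iii), use \eqref{omega} and Lemma \ref{pert}(iv). With probability $1-o(1)$, the event $\cA$ holds for all $i$ with $k_i\ne0$ or $k_i'\ne0$. Lemma \ref{pert} then gives
\[
|\Delta W(e)|^2\lesssim\Bigl(\max_i\1_i\omega_i\Bigr)\frac1N\sum_i\1_i(1+|\cG_{aa}|)(1+|\cG_{bb}|),
\]
which tends to zero in probability.
\end{proof}

A \emph{label} is a bounded Lipschitz function of the norms of finitely many arrays, where these norms do not depend on the signs of the eigenvectors.

\begin{lemma}\label{qlabel}
The variable $q_e$ can be approximated in probability, to any precision, by labels.
\end{lemma}

\begin{proof}
Write $S_j=S_j(s_j)$. In \eqref{gq},
\begin{equation}\label{wdot}
\dot w_{jj}(e)=2N^2\bigl(S_j(a,a)\psi_j(b)^2+S_j(b,b)\psi_j(a)^2+2S_j(a,b)\psi_j(a)\psi_j(b)\bigr).
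\end{equation}
For $j=i+l$, write $S_j(a,a)=-\operatorname{Re}G_{aa}+(S_j+\operatorname{Re}G)(a,a)$, and likewise for $b$. We make three approximations.

First, truncate the spectral sums for $S_j+\operatorname{Re}G$ and for $S_j(a,b)$ to a large fixed window around $i$. Second, insert a smooth cutoff on the gaps in a slightly larger window. Third, replace $\operatorname{Re}\cG_{aa}$ and $\operatorname{Re}\cG_{bb}$ by $h_1h_2(\cG_{aa})$ and $h_1h_2(\cG_{bb})$, with $h_1,h_2\in C_c^\infty$. By Theorems \ref{deloc} and \ref{green}, each error can be made arbitrarily small in $L^1$.

What remains is a finite sum of inner products $\la W,\widetilde W\ra=\frac14(|W+\widetilde W|^2-|W-\widetilde W|^2)$ of arrays, which do not depend on the signs. Truncating the norms produces a label.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stein}(i)]
Uniform integrability follows from \eqref{wdot}, Theorem \ref{green}(ii) and (U1). Lemmas \ref{qlabel} and \ref{slow}(iii), with exchange, give $\Delta q_e\to0$. On the event used for Lemma \ref{slow}(iii), $|\Delta g_e-tq_e|$ is bounded by finitely many sums of the form
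\[
\sum_i\1_\cA\Bigl(C\omega_i^{3/2}+N^{-1/2}|w_{i+l,i+l}(e)|\,\bigl|\Delta k_i-t\dot k_i/\sqrt N\bigr|\Bigr).
\]
These have mean $o(1)$ by \eqref{omega}, Lemma \ref{pert}(v) and the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of the Stein identity}\label{s6}

\subsection{Integration by parts along rotations}
In this subsection $\cB$ is a symmetric matrix. It depends on $X$, and possibly on independent randomness, but not on the signs. We assume
\[
\E\|\cB\|_F^2=O(N),\qquad \E\|\Delta\cB\|_F^2=O(1).
\]
We call $\cB$ \emph{slow} if $\E\|\Delta\cB\|_F^2=o(1)$.

\begin{lemma}[Rotation identity]\label{rot}
Let $k$ be a coefficient, let $1\le m<R$, and put $j=i+m$ and $\hat k_i=k_i(s_i-s_j)$. Then
\begin{equation}\label{rot1}
d\,\E[\hat k_i\mathcal Y_{ij}\cB_{ij}]=\frac d2\E[k_i(\cB_{jj}-\cB_{ii})]+\E\bigl[\bar y\sqrt N\,\hat k_iw_{ij}(e)\la\psi_i,\Delta\cB\,\psi_j\ra\bigr]+o(1).
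\end{equation}
If $\cB$ is slow and bounded in operator norm, and $r=i+l$ with $0<l<m$, then
\begin{equation}\label{rot2}
2\,\E[\hat k_i\mathcal Y_{ij}\cB_{ir}\cB_{jr}]=\E[k_i(\cB_{jr}^2-\cB_{ir}^2)]+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Write $w=w_{ij}(e)$ and $\beta=\cB_{ij}$. The product $w\hat k_i\beta$ does not depend on the signs, and $\hat k$ is a coefficient. By Lemma \ref{resample}(ii) and \eqref{Bjk}, the left side of \eqref{rot1} equals $\E[\bar y\sqrt N\Delta(w\hat k_i\beta)]$. Put
\[
Z_1=|\cB\psi_i|+|\cB\psi_j|,\qquad Z_2=|\cB\Delta\psi_j|+|\Delta\cB\,\psi_i|+|\Delta\cB\,\psi_j'| .
\]
The variable $Z_1$ does not depend on $e$, and $\E Z_1^2=O(1)$. By separation, $\sum_i\1_i\|\cB G(z_i)\|_F^2\lesssim\|\cB\|_F^2$. So Lemma \ref{pert}(iii) gives $N\E\1_\cA Z_2^2=O(A^2)$. By \eqref{omega} and the Cauchy--Schwarz inequality,
\begin{equation}\label{errs}
\E[\1_iN\omega\min(1,\sqrt\omega)Z_1]=o(1),\qquad \E[\1_\cA N\omega Z_2]=o(1).
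\end{equation}

Let the dot act with $\cB$ held fixed. On $\cA$, Lemma \ref{pert} gives
\[
\Delta\beta=t\dot\beta/\sqrt N+\la\psi_i,\Delta\cB\,\psi_j\ra+O(\omega Z_1+\sqrt\omega Z_2),
\]
and therefore
\begin{align*}
\sqrt N\Delta(w\hat k_i\beta)={}&t\,(w\hat k_i\beta)^{\textstyle\cdot}+\sqrt Nw\hat k_i\la\psi_i,\Delta\cB\,\psi_j\ra\\
&+\sqrt Nw\beta\bigl(\Delta\hat k_i-t\dot{\hat k}_i/\sqrt N\bigr)+O(N\omega^{3/2}Z_1+N\omega Z_2).
\end{align*}
The second line is $o(1)$ in $L^1$, by \eqref{errs} and Lemma \ref{pert}(v).

Outside $\cA$ we use Lemma \ref{pert}(iv). There $\sqrt N|w\hat k_i\beta|$ and the dotted term are $O(\1_iN\omega\1(\omega\gtrsim1)Z_1)$, which is covered by \eqref{errs}. The value at $X'$ is handled by exchange. The term with $\Delta\cB$ is $o(1)$ in $L^1$ by the Cauchy--Schwarz inequality. Hence the first line of the expansion holds everywhere, up to $o(1)$ in $L^1$.

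It remains to average the dotted term, using $\E[\bar yt\mid X,e]=1$. Orthogonality and \eqref{dots} give $\E_e\dot w=0$ and $\E_ew\dot{\hat k}_i=0$. They also give
\begin{equation}\label{gen}
\E_ew\dot\psi_i=\frac{d\,\psi_j}{2(s_i-s_j)},\qquad \E_ew\dot\psi_j=-\frac{d\,\psi_i}{2(s_i-s_j)},\qquad \E_ew\dot\psi_r=0\quad(r\ne i,j).
\end{equation}
This proves \eqref{rot1}.

For \eqref{rot2}, take $\beta=\cB_{ir}\cB_{jr}$ and expand each bounded factor in the same way. Every additional error, including the terms with $\Delta\cB$, is $O(N\omega^{3/2}+\sqrt N|w|Z_3)$ on $\cA$. Here $Z_3$ is the sum of the norms of $\Delta\cB$ applied to $\psi_i,\psi_j,\psi_r$ and to their primed versions. Slowness gives $N\E Z_3^2=o(1)$. Now \eqref{gen} yields \eqref{rot2}.
\end{proof}

For large $K$, Theorem \ref{deloc} provides gap cutoffs $\kappa^{(m)}$, $1\le m\le K$, with values in $[0,1]$ and with the following properties. Their common window may be taken as large as we wish. The cutoff $\kappa^{(m)}_i$ vanishes unless $s_{i+m}-s_i\le m\sqrt{\log K}$. Finally,
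\[
\eta_K:=\limsup_N\max_{m\le K}\E(1-\kappa_i^{(m)})\longrightarrow0\qquad(K\to\infty).
\]

\begin{lemma}\label{eth}
If $\cB$ is slow, then $\cB_{i,i+l}\to0$ in probability for every fixed $l\ge1$.
\end{lemma}

\begin{proof}
Clip the eigenvalues of $\cB$ to $[-\Lambda,\Lambda]$. This is the projection onto a convex set, so it preserves slowness. It changes $\sum_i|\cB_{i,i+l}|$ by at most the trace norm of the removed part, which is at most $\|\cB\|_F^2/\Lambda$. We may thus assume $\|\cB\|\le\Lambda$.

Apply \eqref{rot2} with $k=\chi\kappa^{(m)}/m$ and sum over $l<m\le K$. We have $|\hat k|\le\sqrt{\log K}$ and $\sum_j\cB_{jr}^2\le\Lambda^2$. So the sum of the left sides is at most $2\Lambda^2\sqrt{\log K}\,\E|\mathcal Y\psi_i|$ in absolute value. It follows that
\[
\E\cB_{i,i+l}^2\lesssim\Lambda^2\bigl(\eta_K+(\log K)^{-1/2}\bigr)+o(1),
\]
with a constant independent of $K$. Let $K\to\infty$.
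\end{proof}

\subsection{A Lindeberg condition}
The next lemma says that the influence of one entry is spread over many others. It does not follow from delocalization alone.

\begin{lemma}\label{lind}
Let $k$ be a coefficient, let $1\le m<R$, and put
\[
\cK(e_0,e_1)=\frac1N\sum_ik_i\,w_{i,i+m}(e_0)\,w_{i,i+m}(e_1).
\]
Then $N\E\cK^2\lesssim1$, and $N\E\,\cK^2\1(|\cK|>\delta)=o(1)$ for every $\delta>0$.
\end{lemma}

\begin{proof}
The first claim follows from orthogonality. For the same reason, replacing $k_i$ by $\chi_ik_i$ changes $\cK$ negligibly. So we may write $\cK=\la W^0(e_0),W^1(e_1)\ra$, where both arrays have the form $N^{-1/2}(k_iw_{i,i+m})_i$.

Let $V^0=V^0(e_0)$ and $V^1=V^1(e_1)$ be their radial projections onto the ball of radius $\Lambda$, and put $\widehat\cK=\la V^0,V^1\ra$. Orthogonality gives
\begin{equation}\label{bessel}
\E_{e_0}\widehat\cK^2+\E_{e_1}\widehat\cK^2\lesssim\frac{\Lambda^2}N,\qquad N\E(\cK-\widehat\cK)^2\lesssim\sum_{\nu=0,1}\E|W^\nu|^2\1(|W^\nu|>\Lambda).
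\end{equation}
The last bound is small for large $\Lambda$, so it suffices to treat $\widehat\cK$.

For unit $\gamma$ we have $|\la\gamma,\Delta V\ra|\le|\la\gamma,\Delta W\ra|+|\Delta|W||$. So Lemma \ref{slow}(i) holds for $V^0$ and $V^1$. Since $|\Delta V|^2=\la V',\Delta V\ra-\la V,\Delta V\ra$, exchange shows that $N\E|\Delta V|^4=o(1)$. Expanding the inner product, we obtain
\[
N\E_e(\Delta\widehat\cK)^2\le\zeta_0(e_0)+\zeta_1(e_1),\qquad\E\zeta_0+\E\zeta_1=o(1),
\]
where $\zeta_0$ does not depend on $e_1$ and $\zeta_1$ does not depend on $e_0$.

Let $\tau(x)=\operatorname{sign}(x)(|x|-\delta)_+$. Regard $e_0$ as independent randomness and define $B_{e_1}=\sqrt N\,\tau(\widehat\cK(e_0,e_1))$. By \eqref{bessel}, $\|\cB\|_F^2=O(N)$. Also by \eqref{bessel}, the event $|\widehat\cK|>\delta$ has conditional probability $O(1/N)$, given $X$ and either one of $e_0,e_1$. Exchange therefore gives
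\[
\E\|\Delta\cB\|_F^2\lesssim N\,\E\bigl[\1(|\widehat\cK|>\delta)(\zeta_0+\zeta_1)\bigr]=o(1).
\]
So $\cB$ is slow. Since $\widehat\cK$ lies between $0$ and $\cK$, formula \eqref{Bjk} gives
\[
N\E\,\widehat\cK^2\1(|\widehat\cK|>2\delta)\le2N\,\E[\tau(\widehat\cK)\cK]=2d\,\E[k_iw_{i,i+m}(e_0)\cB_{i,i+m}].
\]
Here $w_{i,i+m}(e_0)^2$ is UI. The factor $\cB_{i,i+m}$ is bounded in $L^2$ and tends to zero in probability by Lemma \ref{eth}. Hence the right side is $o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{stein}(ii)}
Fix a large $K$, and let $h_K=\sum_{m\le K}1/m$. Let $\tilde f$ be $f$ with all factors $\chi$ removed. Then $\tilde f_i=f_i$ with probability $1-o(1)$, and $\tilde f_i$ is a smooth function of nearby gaps. Define
\[
\sigma_e^2=\frac1{Nh_K}\sum_i\sum_{m\le K}\frac1m\Bigl(\chi_i\kappa_i^{(m)}(\tilde f_i-\tilde f_{i+m})\,w_{i,i+m}(e)\Bigr)^2 .
\]
Then $\E\sigma_e^2\le C$, with $C$ independent of $K$. Since $\sigma_e$ is the norm of an array, Lemma \ref{slow}(iii) gives $\Delta\sigma_e\to0$.

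By Lemma \ref{qlabel}, it suffices to prove the identity with a label $\tilde q$ in place of $q$, provided that the error does not depend on the label. Assume $\|\Psi\|_\infty\le1$. Let $(y_{e_0})$ be an independent sample of $\bigotimes\mu_{e_0}$, and put
\[
B_{e_0}=\Psi(g_{e_0},\,y_{e_0}-x_{e_0},\,\sigma_{e_0},\,\tilde q_{e_0}).
\]
The second argument changes only if $e=e_0$. So Lemmas \ref{gexp} and \ref{slow}(ii) give
\begin{equation}\label{dB}
\Delta B_{e_0}=\partial_g\Psi\cdot\frac{t\dot g_{e_0}}{\sqrt N}+O\bigl(\min\{|\Delta g_{e_0}|^2,|\Delta g_{e_0}|\}\bigr)+\text{negligible}.
\end{equation}
In particular $\E\|\Delta\cB\|_F^2=O(1)$. Apply \eqref{rot1} with
\[
k_i^{(m)}=\chi_i(\kappa_i^{(m)})^2(\tilde f_i-\tilde f_{i+m})/m,
\]
and sum over $m\le K$. We evaluate the three resulting terms. In the first two, the constants do not depend on $K$ or on the label.

\emph{The left side.} We have $|\hat k^{(m)}|\lesssim\sqrt{\log K}$. So this term is at most
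\[
C\sqrt{\log K}\;\E\|\mathcal Y\|_F\|\cB\|_F/N\lesssim\sqrt{\log K}.
\]

\emph{The first term on the right.} Removing the cutoffs and replacing $\tilde f$ by $f$ costs $O(h_K\sqrt{\eta_K})+o(1)$. After a shift of the index, what remains is
\[
-\frac d2\,\E\Bigl[\cB_{ii}\sum_{m\le K}\frac{2f_i-f_{i+m}-f_{i-m}}m\Bigr]+o(1).
\]
The partial sums of $f$ are bounded, so $\sum_mf_{i\pm m}/m=O(1)$. By \eqref{Bjk}, $d\,\E[f_i\cB_{ii}]=\E[g\Psi]$. The displayed expression is therefore $-h_K\E[g\Psi]+O(1)$.

\emph{The second term on the right.} By \eqref{Bjk}, it equals $d^{-1}\E[\bar yN\cK(e_0,e)\Delta B_{e_0}]$, where $\cK$ is the sum of the kernels of Lemma \ref{lind} with coefficients $\hat k^{(m)}$. Insert \eqref{dB}. The negligible term contributes $o(1)$.

For the nonlinear term, split according to whether $|\Delta g_{e_0}|\le\delta_1$. Since $N\E(\Delta g_{e_0})^2=O(1)$, its contribution is at most a constant times
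\[
\delta_1+\bigl(N\E\,\cK^2\1(|\Delta g_{e_0}|>\delta_1)\bigr)^{1/2}\lesssim\delta_1+\delta_2/\delta_1+o(1).
\]
In the last step we split again according to whether $|\cK|\le\delta_2$, and used Lemma \ref{lind}. As $\delta_1$ and $\delta_2$ are arbitrary, this contribution is $o(1)$.

For the linear term, \eqref{gen} gives
\[
\E_e[w_{ij}(e)\dot g_{e_0}]=\frac d{\sqrt N}\,\frac{f_i-f_j}{s_i-s_j}\,w_{ij}(e_0).
\]
So the linear term contributes
\[
\E\Bigl[\partial_g\Psi\cdot\frac1N\sum_{i,m}k_i^{(m)}(f_i-f_{i+m})w_{i,i+m}(e_0)^2\Bigr]=h_K\E[\sigma^2\partial_g\Psi]+o(1).
\]

Collecting the three terms and dividing by $h_K$, we obtain
\[
\bigl|\E[g\Psi-\sigma^2\partial_g\Psi]\bigr|\le C\bigl(\sqrt{\eta_K}+(\log K)^{-1/2}\bigr)+o(1).
\]
Taking $K$ large completes the proof.\qed

\section{Proof of the a priori bounds}\label{s7}

\subsection{Anticoncentration of one row}
Fix a site $c$, and let $\xi$ be the corresponding row or column of $X$. We condition on the rest of $X$, so that $\xi$ still satisfies \eqref{ass2}.

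\begin{lemma}\label{fisher}
Let $\eps>0$.

\textup{(i)} Let $Q_j$ be positive semidefinite matrices with $\sum_jQ_j\le I$. Suppose that $\sum_b\min\{Q_j(b,b),\eps\}\ge k$ for every $j$, where $k\ge k_0(\theta)$. Then
\[
\E\sum_j(\xi^TQ_j\xi+\eps)^{-1}\le C_\theta N/k^2 .
\]

\textup{(ii)} Let $v_j$ be orthonormal vectors with $\sum_bv_j(b)^2\1(|v_j(b)|\le\eps)\ge\frac12$. Then
\[
\E\,\#\{j:|\la\xi,v_j\ra|\le\eps\}\le C_\theta\,\eps N .
\]
\end{lemma}

\begin{proof}
Let $h(\xi)$ be a vector field. Lemma \ref{resample}(ii) gives
\begin{equation}\label{rowibp}
\sum_b\E\Bigl[\frac{(y-y')^2}{2\Var\mu_b}\cdot\frac{h_b(y)-h_b(y')}{y-y'}\Bigr]=\E\la Y,h\ra\lesssim\bigl(N\,\E|h|^2\bigr)^{1/2}.
\end{equation}
Here $y,y'$ are independent samples of $\mu_b$, substituted for $\xi_b$. The first factor is bounded and has mean one.

(i) Put $D_j=\xi^TQ_j\xi+\eps$, $S=\sum_jD_j^{-1}$ and $h=\sum_jQ_j\xi/D_j$. Since $\sum Q_j\le I$, we have $|h|^2\le S$. Fix $j$ and $b$, and write $Q=Q_j$. Let $\beta,\beta'$ and $D,D'$ be the values of $(Q\xi)_b$ and $D_j$ at $y,y'$, labelled so that $D\le D'$. Then
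\[
\frac{\beta/D-\beta'/D'}{y-y'}=\frac{Q_{bb}}{D'}-\frac{\beta(\beta+\beta')}{DD'}\ge\frac{Q_{bb}}{D'}-2\frac{\beta^2}{D^2}-2\frac{\beta'^2}{D'^2}.
\]
We have $D'\lesssim D_j(\xi)+Q_{bb}$, so the first term is at least a constant times $\min\{Q_{bb},\eps\}/D_j(\xi)$. By \eqref{ass2}, the negative terms may be evaluated at $\xi$ at the cost of a constant. Their sum over $b$ is then $O(|Q\xi|^2/D_j^2)=O(1/D_j)$. Thus \eqref{rowibp} gives $(k-C)\E S\lesssim(N\,\E S)^{1/2}$, which proves (i).

(ii) Take $h=\sum_jv_jT(\la\xi,v_j\ra)$, where $T(x)$ is $x/(\eps+\eps/\theta)$ clipped to $[-1,1]$. Then $|h|^2\lesssim N$. Each $j$ makes a nonnegative contribution to the left side of \eqref{rowibp}. When $|\la\xi,v_j\ra|\le\eps$, this contribution is at least a constant times $1/\eps$.
\end{proof}

Let $G^{(c)}$ be the resolvent with the site $c$ removed. The Schur complement formula gives
\begin{equation}\label{schur}
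\frac{\im G_{cc}}{|G_{cc}|^2}=\im z+N\xi^T(\im G^{(c)})\xi .
\end{equation}
By interlacing, for $2\le j\le N$ the minor has a singular value that, in our units, lies in $[s_{j-1},s_j]$. Let $\hat v_j$ be its singular vector on the side of $\xi$. Suppose that $I$ is an interval of indices with $s_{\max I}-s_{\min I}\le\eta$. Taking $z=s_{\min I}+\eta\sqrt{-1}$ in \eqref{schur}, we get
\begin{equation}\label{product}
\Bigl(\sum_{j\in I}N\psi_j(c)^2\Bigr)\Bigl(\sum_{j\in I,\ j\ne\min I}\la\xi,\hat v_j\ra^2\Bigr)\le8\eta^2 .
\end{equation}

\subsection{Proof of Theorem \ref{deloc}}
By \eqref{ass1}, $\sum s_j^2\lesssim N^3$. Hence $s_j\lesssim N/\sqrt\delta$ for $j\le(1-\delta)N$. Telescoping proves the last assertion, which includes the upper bound on the gaps.

\emph{Uniform integrability.} Cover all but $O(\delta N)$ of the indices up to $(1-\delta)N$ by disjoint intervals of the same length, a power of two in $[\delta N/2,\delta N]$. Subdivide them dyadically into blocks $J$ of length $k$, a large fixed power of two.

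Call a block \emph{good} if every dyadic interval $I$ containing it has $s_{\max I}-s_{\min I}\le|I|/\delta^2$. The maximal intervals violating this bound are disjoint, so they contain $O(\delta N)$ indices in total. Since $\E_cN\psi_j(c)^2\le1$, the indices outside good blocks contribute $O(\delta)$ to $\E N\psi_i(c)^2$.

Fix $c$. Let $m_I$ be the average of $N\psi_j(c)^2$ over $I$. For a block $J$ put
\[
\phi_J=k\Big/\Bigl(1+\sum_{j\in J,\ j\ne\min J}\la\xi,\hat v_j\ra^2\Bigr).
\]
Lemma \ref{fisher}(i) with $\eps=1$ shows that the average of $\phi$ over the blocks has mean $O(1)$.

Suppose that $I$ contains a good block and that $m_I>\Lambda$ for some $\Lambda\le k$. By \eqref{product}, the average of $1/\phi$ over $I$ is at most $8\delta^{-4}/\Lambda+1/k\le9\delta^{-4}/\Lambda$. By Jensen's inequality, the average of $\sqrt\phi$ over $I$ is at least $\delta^2\sqrt\Lambda/3$.

Let $\phi^*$ be the dyadic maximal function of $\sqrt\phi$. Let $\mathfrak m$ be the sum of $\psi_j(c)^2$ over the good blocks with $m_J>k$. Take $\Lambda\in[2/\delta,k]$. The top intervals have $m_I\le2/\delta$. So each of these blocks lies in a maximal dyadic interval $I$ with $m_I>\Lambda$, and this interval has $m_I\le2\Lambda$. Therefore
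\[
\mathfrak m\le\frac{2\Lambda}N\,\#\{j:\phi^*(j)\ge\delta^2\sqrt\Lambda/3\}.
\]
Sum over the powers of two $\Lambda\in[2/\delta,k]$ and apply Doob's $L^2$ maximal inequality. This gives
\[
\E\mathfrak m\lesssim\delta^{-4}/\log(k\delta).
\]
On the other good blocks, $N\psi_j(c)^2\le k^2$. Letting $k\to\infty$ and then $\delta\to0$ proves uniform integrability. The bound depends only on $\theta$, so it also applies to the minors.

\emph{Small gaps.} By the result for the minors, $\hat v_{i+1}$ satisfies the hypothesis of Lemma \ref{fisher}(ii) with probability tending to one. Hence $\limsup_N\PP(|\la\xi,\hat v_{i+1}\ra|\le\eps)\lesssim\eps$. If $s_{i+1}-s_i\le\eps^2$ and $|\la\xi,\hat v_{i+1}\ra|>\eps$, then \eqref{product} gives $N\psi_i(c)^2\le8\eps^2$. Since $\E_cN\psi_i(c)^2=N/(M+N)$, we conclude that
\[
\PP(s_{i+1}-s_i\le\eps^2)\lesssim\eps^2+\E\bigl[N\psi_i(c)^2\1(|\la\xi,\hat v_{i+1}\ra|\le\eps)\bigr].
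\]
By uniform integrability, the right side vanishes as $N\to\infty$ and then $\eps\to0$.\qed

\subsection{Proof of Theorem \ref{green}}
(i) By separation, $\sum_{i\text{ regular}}|s_\alpha-z_i|^{-2}\lesssim1$ for every $\alpha$. This gives the first bound, even with $\1_i$ replaced by the indicator that $i$ is regular. In the same way, the terms with $|s_\alpha-s_i|>L'$ contribute $O(1/L')$ to the tail.

Consider the remaining terms. If $\alpha$ is a positive index, it is an endpoint of $L$ consecutive gaps of total length at most $L'$. By Theorem \ref{deloc}, the expected fraction of such $\alpha$ vanishes as $L\to\infty$ for fixed $L'$. If $\alpha$ is not a positive index, then $s_i\le L'$. There are $O(L')$ such active indices $i$, and together they contribute $O(AL'/N)$. This proves (i).

(ii) and (iii). By (i), we may truncate the spectral sums of $\1_i\im\cG_{cc}$ and $\1_i\cG_{cc'}$ to a fixed window, with small errors in $L^1$ and $L^2$ respectively. Theorem \ref{deloc} and (U1) then show that $\1_i\im\cG_{cc}$ and $\1_i|\cG_{cc'}|^2$ are UI. The real part of $\cG_{cc}$ needs a further argument.

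Call a regular index $i$ \emph{spread} if
\[
\sum_{c'}\min\Bigl\{\sum_{|j-i|<R}\psi_j(c')^2,\ \Lambda/N\Bigr\}\ge R/2,
\]
both when $c'$ runs over the rows and when it runs over the columns. By Theorem \ref{deloc}, the probability that $i$ is regular but not spread is asymptotically at most some $\delta(\Lambda)$, with $\delta(\Lambda)\to0$ as $\Lambda\to\infty$.

Put $\eta=2R/\eps$. For $E\in\eta\mathbb Z$, let $Q_E$ be the restriction of $(\eta/5)\im G^{(c)}(E+\eta\sqrt{-1})$ to the coordinates of $\xi$. Then $\sum_EQ_E\le I$. Since $G-G^{(c)}$ has rank one, replacing $G^{(c)}$ by $G$ changes $Q_E$ by at most $1$ in trace norm. So if $E$ is the lattice point nearest to $s_i$ and $i$ is spread, then
\[
\sum_b\min\{Q_E(b,b),\Lambda/N\}\ge R/20-1\ge k_0 .
\]
The last inequality defines $R_0$. Apply Lemma \ref{fisher}(i) to all $Q_E$ satisfying this bound. Each $E$ is nearest to $O(1)$ regular indices. By \eqref{schur} and \eqref{harnack},
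\begin{equation}\label{Z}
\E Z\le C,\qquad\text{where}\quad Z=\frac{\1(i\text{ spread})\,|\cG_{cc}|^2}{\im\cG_{cc}+\Lambda|\cG_{cc}|^2/N},
\end{equation}
and $C$ does not depend on $\Lambda$.

Note that $|\cG_{cc}|^2/N\le\im\cG_{cc}$. So for spread $i$ we have $A_i^2\lesssim(1+\Lambda)\,\E_cZ\cdot\im\Tr G$. An index is spread with probability close to one when $\eps$ is small and $\Lambda$ is large. This proves (iii).

For any event $S$, \eqref{Z} and the Cauchy--Schwarz inequality give
\[
\E\1_S\1_i|\cG_{cc}|\lesssim\bigl(\E\1_S\1_i\im\cG_{cc}+\Lambda\,\E\1_i|\cG_{cc}|^2/N\bigr)^{1/2}+A\,\PP(i\text{ regular, not spread}).
\]
Moreover,
\[
\E\1_i|\cG_{cc}|^2/N\lesssim AN^{-1/2}+\E\bigl[\1_i\im\cG_{cc}\,\1(|\cG_{cc}|>\sqrt N)\bigr].
\]
This tends to zero as $N\to\infty$, because $\1_i\im\cG_{cc}$ is UI and $\PP(\1_i|\cG_{cc}|>\sqrt N)\lesssim AN^{-1/2}$. Letting $\Lambda\to\infty$, we get
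\[
\limsup_N\E\1_S\1_i|\cG_{cc}|\lesssim\limsup_N\bigl(\E\1_S\1_i\im\cG_{cc}\bigr)^{1/2},
\]
uniformly in $A$. Thus $\1_i|\cG_{cc}|$ has bounded mean, and has small mean on events of small probability. It is therefore UI.\qed

\section{Universality of convex log-gases}\label{s8}

We compare every convex log-gas with one fixed product measure, at the cost of a factor $e^{\eps' K}$ with $\eps'$ small. The product measure has exponential concentration, which absorbs this factor. Throughout, $\varphi(r)=r-1-\log r\ge0$.

\subsection{Three lemmas}

\begin{lemma}\label{convex}
Let $\cE:\R^a\times\R^b\to[0,\infty]$ be convex with minimum $0$, and consider the probability measure proportional to $e^{-\cE}$. Then $\E e^{\cE/2}\le2^{a+b}$. Put $\bar\cE(r)=\inf_v\cE(r,v)$. For $0<\eps<1$, the density of the first component is at most
\[
\eps^{-b}(1-\eps)^{-a}\,e^{-(1-\eps)\bar\cE(r)}\Big/\int e^{-\bar\cE}.
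\]
\end{lemma}

\begin{proof}
Place the minimum at the origin. Then $\cE(x)/2\ge\cE(x/2)$, which gives the first claim. Let $\rho(r)=\int e^{-\cE(r,v)}dv$. By convexity,
\[
\rho((1-\eps)r'+\eps r)\ge\eps^be^{-(1-\eps)\bar\cE(r')}\int e^{-\eps\cE(r,v)}dv\ge\eps^be^{-\bar\cE(r')}e^{(1-\eps)\bar\cE(r)}\rho(r).
\]
Integrate over $r'$.
\end{proof}

Let $\gamma$ be the minimizer of $\cH$ on the slice, and let $d_i=\gamma_{i+1}-\gamma_i$. The differential of $\cH$ at $\gamma$ vanishes along the slice, so
\begin{equation}\label{bregman}
\cE(x):=\cH(x)-\cH(\gamma)=\sum_{i<j}\varphi\Bigl(\frac{x_j-x_i}{\gamma_j-\gamma_i}\Bigr)+\sum_i\bigl[U(x_i)-U(\gamma_i)-U'(\gamma_i)(x_i-\gamma_i)\bigr].
\end{equation}
All terms are nonnegative.

\begin{lemma}\label{fekete}
Let $\ell=\lfloor K^{1/8}\rfloor$. Uniformly in $U$, all but $o(K)$ indices $p$ are \emph{flat}, meaning that for $|i-p|\le\ell$,
\[
\frac{d_i}{d_p}=1+o(1),\qquad d_i\bigl(U'(\gamma_{i+1})-U'(\gamma_i)\bigr)=o(1),\qquad \sum_{|j-p|>\ell}\frac{d_p^2}{(\gamma_j-\gamma_p)^2}=o(1).
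\]
\end{lemma}

\begin{proof}
The quantity $U'(\gamma_i)-\sum_{j\ne i}(\gamma_i-\gamma_j)^{-1}$ does not depend on $i$. Subtract the equations for $i$ and $i+1$, multiply by $d_i$, and sum. Put
\[
D_{ij}=\frac{(d_i-d_j)^2}{(\gamma_j-\gamma_i)(\gamma_{j+1}-\gamma_{i+1})},\qquad V_i=d_i\bigl(U'(\gamma_{i+1})-U'(\gamma_i)\bigr)\ge0 .
\]
The result is
\[
\sum_{i<j}D_{ij}+\sum_iV_i=T+T',\qquad T=\sum_j\frac{d_j}{\gamma_{j+1}-\gamma_1},\quad T'=\sum_j\frac{d_j}{\gamma_K-\gamma_j}.
\]
By reflection we may assume $T'\le T$. Let $t_j\le1$ be the terms of $T$. Then
\[
\sum_{i<j}D_{ij}\ge\sum_{i<j}\frac{d_j^2-2d_id_j}{(\gamma_{j+1}-\gamma_1)^2}\ge\sum_j(jt_j^2-3t_j).
\]
So $\sum jt_j^2\le5T$. By the Cauchy--Schwarz inequality, $T\le5(1+\log K)$.

It follows that all but $o(K)$ indices $p$ satisfy $V_i+\sum_{j\ne i}D_{ij}\le K^{-1/2}$ for all $|i-p|\le\ell$. This gives the second property. Since $D_{i,i+1}=(d_i-d_{i+1})^2/(d_id_{i+1})$, it also gives the first. For the third, use $d_p^2\le(d_p-d_j)^2+2d_pd_j$:
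\[
\sum_{j\ge p+\ell}\frac{d_p^2}{(\gamma_{j+1}-\gamma_p)^2}\le K^{-1/2}+\frac{2d_p}{\gamma_{p+\ell}-\gamma_p}=o(1).
\]
The indices to the left of $p$ are treated in the same way.
\end{proof}

For $r\in(0,\infty)^J$, let $r_{ij}$ be the average of $r_{i+1},\dots,r_j$. Define
\[
\cE_J(r)=\sum_{0\le i<j\le J}\varphi(r_{ij}),\qquad Z_J=\int e^{-\cE_J},\qquad \pi_J=e^{-\cE_J}/Z_J .
\]
Fix a small $\eps>0$. Let $\mathcal R_J$ be the set of $r$ such that all $\varphi(r_{0m})$ and $\varphi(r_{J-m,J})$ are at most $40$, and
\[
\sum_{m=1}^Jm\bigl(\varphi(r_{0m})+\varphi(r_{J-m,J})\bigr)\le\eps^5J .
\]

Put $J'=\lceil\eps J\rceil$. To $r$ we associate a displacement $u(r):\mathbb Z\to\R$, supported in $[0,J+J']$, by
\[
u_m=\sum_{l\le m}(r_l-1)\quad(0\le m\le J),\qquad u_{J+m}=u_J\Bigl(1-\frac m{J'}\Bigr)+h\,\frac{\min(m,J'-m)}{J'}\quad(0\le m\le J').
\]
The number $h$ is chosen so that $\sum u_m=0$.

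\begin{lemma}\label{screen}
For large $J$ we have $\pi_J(\mathcal R_J)\ge e^{-\eps J}$. For $r\in\mathcal R_J$, the increments of $u$ outside $[0,J]$ are $O(\sqrt{\eps/J})$, and
\[
\sum\frac{(u_j-u_i)^2}{(j-i)^2}\lesssim\eps J,
\]
where the sum is over the pairs $i<j$ not contained in $[0,J]$. The constants are absolute.
\end{lemma}

\begin{proof}
The sequence $Z_J$ is submultiplicative. Restricting the integral to $|u_m|\le1/4$ shows that $Z_J\ge e^{-CJ}$. Hence $J^{-1}\log Z_J$ has a finite limit $\mathfrak f$.

By Lemma \ref{convex}, $\E_{\pi_L}\cE_L\le2L$. Along a subsequence $L\to\infty$, the limits $a_m=\lim L^{-1}\sum_i\E_{\pi_L}\varphi(r_{i,i+m})$ therefore exist, and $\sum a_m\le2$. In particular $\sum_{m\le J}ma_m=o(J)$. By Markov's inequality, for large $J$ a uniformly placed window of length $J$ lies in $\mathcal R_J$ with limiting probability at least $4/5$.

So there is a family of $L/J+O(1)$ disjoint windows of which at least half lie in $\mathcal R_J$, with probability at least $1/2$. In $\cE_L$, keep only the terms inside these windows and the terms $\varphi(r_l)$ of the $O(J)$ remaining coordinates. This gives
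\[
\tfrac12Z_L\le C_J\bigl(2Z_J\,\pi_J(\mathcal R_J)^{1/2}\bigr)^{L/J+O(1)}.
\]
Letting $L\to\infty$, we obtain $\log\pi_J(\mathcal R_J)\ge2(J\mathfrak f-\log2Z_J)=-o(J)$.

For $r\in\mathcal R_J$ we have $\sum_m\bigl(u_m^2+(u_J-u_{J-m})^2\bigr)/m\lesssim\eps^5J$. It follows that $\sum_{m\le J}u_m^2\lesssim\eps^5J^2$, $u_J^2\lesssim\eps^5J$ and $h^2\lesssim\eps^3J$. Let $\bar u$ agree with $u$ outside $(0,J)$ and be linear on $[0,J]$. It is $O(\sqrt{\eps/J})$-Lipschitz and supported in $[0,2J]$, so it contributes $O(\eps J)$ to the sum. The difference $u-\bar u$ contributes at most
\[
C\sum_{0<m<J}(u_m-\bar u_m)^2\Bigl(\frac1m+\frac1{J-m}\Bigr)\lesssim\eps^5J .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{loggas}}
Fix $\eps$, then fix a large $J\ge1/\eps$, and let $K\to\infty$. Let $\mathcal P$ be the set of flat multiples of $J+J'$. For $p\in\mathcal P$, call $[p,p+J]$ a \emph{core}, and put
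\[
r^p_l=(x_{p+l}-x_{p+l-1})/d_{p+l-1},\qquad1\le l\le J .
\]
Complete $r=(r^p)_{p\in\mathcal P}$ to affine coordinates on the slice. This takes $O(\eps K)$ further coordinates. Let $\bar\cE(r)$ be the infimum of \eqref{bregman} over them, and let $\cE^*(r)=\sum_p\cE_J(r^p)$.

Inside a core, the ratios in \eqref{bregman} are $(1+o(1))r^p_{ij}$. Also $\varphi((1+o(1))r)=\varphi(r)+o(1+\varphi(r))$. So the pairs inside cores contribute $(1+o(1))\cE^*+o(K)$, and
\begin{equation}\label{lower}
\bar\cE\ge(1-o(1))\cE^*-o(K).
\end{equation}

For the reverse bound, suppose that every $r^p$ lies in $\mathcal R_J$. Put $\tilde r_l^p=1+(r_l^p-1)d_{p+l-1}/d_p$, which equals $r_l^p+o(1)$. Define
\[
x_i=\gamma_i+\sum_{p\in\mathcal P}d_p\,u_{i-p}(\tilde r^p).
\]
This configuration is increasing, lies on the slice, and has coordinates $r$. By Lemma \ref{fekete}, its potential terms in \eqref{bregman} sum to $o(K)$.

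Consider a pair $i<j$ not contained in one core. Its ratio is a weighted average of ratios of initial or final segments of cores, and of gaps outside the cores. It therefore lies in an absolute compact subset of $(0,\infty)$, where $\varphi(r)\lesssim(r-1)^2$. At most two values of $p$ contribute to $x_j-x_i-(\gamma_j-\gamma_i)$. For each $p$, use Lemma \ref{screen} for the pairs within distance $\ell$ of $p$, and Lemma \ref{fekete} for the others. These pairs then contribute $O(\eps K)$ in total. Hence
\begin{equation}\label{upper}
\bar\cE\le(1+o(1))\cE^*+C\eps K\quad\text{on }\mathcal R_J^{\mathcal P},\qquad\text{and so}\qquad\int e^{-\bar\cE}\ge e^{-C\eps K}Z_J^{|\mathcal P|}.
\end{equation}

By Lemma \ref{convex} and \eqref{lower}, $\cE^*\le3K$ with probability tending to one. By Lemma \ref{convex}, \eqref{lower} and \eqref{upper}, on this set the density of $r$ is at most
\begin{equation}\label{compare}
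e^{CK\eps\log(1/\eps)}\,\pi,\qquad\text{where }\pi=\pi_J^{\otimes\mathcal P}.
\end{equation}

We now prove concentration under $\pi$ by Maurey's argument \cite{Mau}. Keep only the nearest-neighbor terms of $\cE^*$ and use convexity for the others. This gives
\[
\cE^*(r)+\cE^*(r')-2\cE^*\Bigl(\frac{r+r'}2\Bigr)\ge\sum_l\log\frac{(r_l+r_l')^2}{4r_lr_l'}\ge c\sum_l\min\Bigl\{1,\log^2\frac{r_l}{r_l'}\Bigr\}.
\]
By the Pr\'ekopa--Leindler inequality, $\pi(S)\pi(S')\le e^{-\Lambda}$ whenever the right side is at least $\Lambda$ on $S\times S'$.

Let $\Phi(r)$ be the sum of the statistics $F$ over all runs of $n+1$ gaps inside a core, computed with the $r_l^p$ as gaps. If $|\Phi(r)-\Phi(r')|\ge\tau K$, the right side above is at least $c\tau^2K$, with $c$ depending only on $F$. So $\Phi$ is within $\tau K$ of its median, except with $\pi$-probability $4e^{-c\tau^2K}$. The median is within $O(\sqrt K)$ of the mean.

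Take $\tau=C'\sqrt{\eps\log(1/\eps)}$ with $C'$ large. By \eqref{compare}, the same bound on $\Phi$ holds for the log-gas with probability tending to one. We have $\sum_lF_l(x)=\Phi+O(\eps K)$ and $\E_\pi\Phi=Kc_\eps+O(\eps K)$, where the number $c_\eps$ depends only on $F$ and $J$. Therefore
\[
\limsup_{K\to\infty}\ \sup\ \E\Bigl|\frac1K\sum_lF_l(x)-c_\eps\Bigr|\lesssim\sqrt{\eps\log(1/\eps)},
\]
where the supremum is over all convex log-gases. This forces $c_\eps$ to converge as $\eps\to0$. The GOE eigenvalues conditioned on their sum form a convex log-gas, so the limit is $\la F\ra$.\qed

\end{document}
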